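\documentclass[reqno, a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb, amsmath, amsthm, enumitem}
\setlist[enumerate]{label=\upshape(\arabic*)}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Fr}{\mathfrak F}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks
\begin{document}
\title[The zeroth law for primitive equations with L\'evy noise]{The zeroth law of turbulence for primitive equations with L\'evy noise}
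\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the zeroth law of turbulence for the two-dimensional viscous primitive equations with linear drag and additive L\'evy noise. The noise does not depend on the viscosity; a single Brownian motion or Poisson process acting on a fixed smooth profile is enough. As the viscosity vanishes, the mean energy of every stationary solution stays bounded, its mean viscous dissipation stays above a positive constant, and a positive energy flux crosses a growing range of wave numbers. The lower bound on the dissipation also holds for all solutions driven by a fixed smooth time-periodic force. Without drag, we obtain anomalous dissipation on every finite time interval and a strict energy defect for inviscid limits of invariant measures under rare kicks. The proof shows that a flow which dissipates little energy nearly satisfies a family of conservation laws of Benney type, and that these laws are incompatible across a vorticity front.
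\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The primitive equations}

The primitive equations govern an incompressible fluid in hydrostatic balance. We study their statistical behaviour at small viscosity, for a homogeneous nonrotating fluid in the channel $\mathcal O=\TT\times(0,1)$, where $\TT=\mathbb R/\mathbb Z$. With horizontal velocity $v$, vertical velocity $w$ and pressure $p$, the system is
\begin{equation}\label{eq:PE}
\begin{cases}
\mathrm dv+(v\partial_xv+w\partial_zv+\partial_xp+\gamma v-\nu\Delta v)\dd t=\mathrm dZ,\\
\partial_zp=0,\quad \partial_xv+\partial_zw=0,\\
\partial_zv=w=0\quad\text{for }z=0,1.
\end{cases}
\end{equation}
Here $\nabla=(\partial_x,\partial_z)$, $\Delta=\partial_{xx}+\partial_{zz}$, $\nu\in(0,1]$ is the viscosity, $\gamma\geq0$ is a drag coefficient and $Z$ is a L\'evy process. Solutions of \eqref{eq:PE} are the solutions of the three-dimensional system that move in vertical planes and do not depend on the second horizontal variable.

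The mathematical theory goes back to Lions, Temam and Wang \cite{LTW}. At fixed viscosity, global regularity is known in two dimensions \cite{PTW} and, by the theorem of Cao and Titi \cite{CT}, in three. Li, Liu, Titi and Wang \cite{LLTW} recently proved uniqueness of two-dimensional weak solutions. The inviscid equations are ill-posed in Sobolev spaces \cite{Renardy} and can blow up \cite{CINT}. Boutros, Markfelder and Titi \cite{BMT} gave conditions of Onsager type under which they conserve energy.

\subsection{Stochastic primitive equations and the zeroth law}

For L\'evy noise, Sun and Gao \cite{SG} proved well-posedness in two dimensions. Shen, Li and Sun \cite{SLS}, whose work is our starting point, proved global well-posedness and a small-noise large deviation principle in three dimensions. For Wiener noise, Glatt-Holtz, Kukavica, Vicol and Ziane \cite{GKVZ} constructed invariant measures, and Lin, Liu and Lu \cite{LLL} proved a spectral gap under degenerate forcing. All these results concern a fixed viscosity. The motivation given in \cite{LLL} is to describe hydrostatic turbulence, in which a stationary flux carries energy from the forced scales to the dissipative ones.

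The basic hypothesis of such a description is the \emph{zeroth law of turbulence} \cite{Frisch}. It states that, in statistical equilibrium under a fixed large-scale force,
\begin{equation}\label{eq:zeroth}
\limsup_{\nu\to0}\EE|v^\nu|_2^2<\infty\qquad\text{and}\qquad\liminf_{\nu\to0}\nu\,\EE|\nabla v^\nu|_2^2>0 .
\end{equation}
This is known for the Burgers equation \cite{BK} and for dyadic models \cite{FGV}. It is false for the planar Navier--Stokes equations with drag, where even the enstrophy dissipation vanishes \cite{CR,BF}. For the three-dimensional Navier--Stokes equations, a weak form of it is the hypothesis under which the $4/5$ law is derived in \cite{BCPW}. Bru\`e and De Lellis \cite{BD} and Cheskidov \cite{Ches} constructed Navier--Stokes flows with anomalous dissipation. Their examples are particular solutions, and the forces depend on $\nu$.

We prove \eqref{eq:zeroth} for all stationary solutions of \eqref{eq:PE} with $\gamma>0$. To our knowledge, this is the first such result for the velocity of an incompressible fluid model with a smooth force that is independent of the viscosity.

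\subsection{Main results}

The phase space $\Y$ consists of velocities with zero vertical average and bounded vorticity $\partial_zv$. The noise has the form
\[
Z(t)=(z-\tfrac12)\zeta(t,x)+G(t).
\]
Under Assumption \ref{asm:noise}, $\zeta$ is an arbitrary centred square-integrable L\'evy process in $H^3(\TT)$, and $G$ is a jump process of finite variation with arbitrary spatial profiles. Assumption \ref{asm:front} is an open nondegeneracy condition. Both assumptions hold for noises of rank one and for nondegenerate noises in finitely many modes; see Example \ref{ex:noise}.

Let $I=\frac12\EE|Z(1)|_2^2$ be the rate of energy input, and let $P_k$ be the projection onto the horizontal wave numbers $|n|\le k$. The mean energy flux of a stationary solution through wave number $k$ is
\[
\Pi_k=\EE\int_0^1\langle v\partial_xv+w\partial_zv,P_kv\rangle\dd t .
\]

\begin{theorem}[Zeroth law]\label{thm:zeroth}
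Let $\gamma>0$ and let Assumptions \ref{asm:noise} and \ref{asm:front} hold. There are $c,\nu_0,k_0>0$ such that the following holds for all $\nu\le\nu_0$.
\begin{enumerate}
\item Stationary solutions exist, and each of them satisfies
\[
\gamma\,\EE|v|_2^2\le I,\qquad c\le\nu\,\EE|\partial_xv|_2^2\le I .
\]
\item Each stationary solution satisfies $c\le\Pi_k\le I$ for $k_0\le k\le c\nu^{-1/2}$.
\item For every initial datum in $\Y$,
\[
\liminf_{t\to\infty}\frac\nu t\,\EE\int_0^t|\partial_xv|_2^2\dd s\ge c .
\]
\end{enumerate}
\end{theorem}

The same mechanism works for a deterministic force.

\begin{theorem}[Smooth periodic force]\label{thm:periodic}
Let $\gamma>0$. There are a smooth time-periodic force $f$, which is a trigonometric polynomial in space, and constants $c,C,\nu_0>0$ with the following property. For $\mathrm dZ=f\dd t$, every $\nu\le\nu_0$ and every initial datum in $\Y$,
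\[
\limsup_{t\to\infty}|v(t)|_\infty\le C,\qquad
\liminf_{t\to\infty}\frac\nu t\int_0^t|\partial_xv|_2^2\dd s\ge c .
\]
\end{theorem}

The drag is used only to keep the flow bounded over long times. The next two results do not need it.

\begin{theorem}[Anomalous dissipation in finite time]\label{thm:finite}
Let $\gamma\ge0$ and let Assumptions \ref{asm:noise} and \ref{asm:front} hold. For all $R,T>0$ there are $c,\nu_0>0$ such that
\[
\nu\,\EE\int_0^T|\partial_xv|_2^2\dd t\ge c
\]
whenever $\nu\le\nu_0$ and the initial datum $v_0\in\Y$ satisfies $|\partial_zv_0|_\infty\le R$.
\end{theorem}

In the last theorem the energy input is proportional to $\nu$, as in Kuksin's inviscid limit \cite[Chapter 5]{KS}. For the planar Navier--Stokes equations on a torus, the energy balance passes to this limit. Here it does not. The space $E$ and its open subsets $\Fr(x_0,\ell)$ are defined in Section \ref{sec:frame}.

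\begin{theorem}[Energy defect without drag]\label{thm:kicks}
Let $\gamma=0$. Let $\mathsf n$ be a finite measure on $E$ with zero mean and finite second moment, and suppose that $\mathsf n(a\Fr(x_0,\ell))>0$ for some $a>0$, $x_0$ and $\ell$. Let $Z$ be the compound Poisson process with L\'evy measure $\nu\mathsf n$, and put $I_0=\frac12\int|g|_2^2\,\mathsf n(\mathrm dg)$. Then invariant measures $\mu_\nu$ exist, and they form a tight family in $L^2(\mathcal O)$. There is $c>0$ such that
\[
\int|\nabla v|_2^2\dd\mu_\nu=I_0,\qquad\int|\nabla v|_2^2\dd\mu_0\le I_0-c
\]
for every weak limit point $\mu_0$ as $\nu\to0$.
\end{theorem}

\begin{remark}
We do not treat rotation, temperature, or perturbations depending on the second horizontal variable. The part of the noise with infinite variation must be linear in $z$. We also leave open whether \eqref{eq:zeroth} holds for $\gamma=0$ and a fixed noise. The constants $c$ given by the proofs are very small.
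\end{remark}

\subsection{Proof strategy}

For each vertical column and each $\lambda\geq1$, define $K>\max_zv$ by $\int_0^1(K-v)^{-1}\dd z=\lambda$. Smooth inviscid solutions satisfy
\[
\partial_tK+\partial_x(\tfrac12K^2+p)=0 .
\]
This is the rigid-lid form of the conservation laws for long waves found by Benney \cite{Benney}; see also \cite{Miura,Zakharov}. Our first observation is that, when the vorticity is bounded, the viscous error in this law is controlled by the \emph{energy} dissipation. A flow that dissipates little energy therefore nearly obeys all these laws, including the limiting ones for $\max_zv$ and $\min_zv$.

The second observation concerns columns with $|\partial_zv|\le1$. A linear combination of four conserved densities is nonnegative on such columns, and it is small only near rest and near the Couette profiles $\pm(z-\frac12)$. A flow that starts with Couette columns on the left and rest on the right thus keeps every column near one of these states. The laws for the maximum and the minimum cannot both hold across such a front, so a definite amount of energy must be lost. This resembles the classical loss of energy in a bore \cite{BL}. No description of the turbulent flow is needed.

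Finally, the noise creates a strong front from any bounded state with a probability independent of $\nu$. To control the walls during this step, we use a layer of thickness proportional to $\nu$, following Kato \cite{Kato}. The drag makes bounded states recurrent, uniformly in $\nu$.

\subsection{Organisation of the paper}

Section \ref{sec:frame} constructs the solutions and states the assumptions. Section \ref{sec:front} proves the lower bound at a front. Section \ref{sec:proofs} deduces the four theorems.

\section{Mathematical framework}\label{sec:frame}

\subsection{Functional spaces}

We write $\overline u=\int_0^1u\dd z$, $|\cdot|_q$ for the $L^q$ norm and $\langle\cdot,\cdot\rangle$ for the $L^2$ inner product. Set
\begin{gather*}
H=\{v\in L^2(\mathcal O):\overline v=0\},\qquad V=H\cap H^1(\mathcal O),\qquad E=H\cap C^1(\overline{\mathcal O}),\\
\Y=\{v\in H:\partial_zv\in L^\infty(\mathcal O)\},\qquad\|v\|_\Y=|\partial_zv|_\infty .
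\end{gather*}
Then $|v|_\infty\le\frac12\|v\|_\Y$. For $v\in V$ the vertical velocity is $w(v)=-\int_0^z\partial_xv\dd z'$, and we put $B(u,v)=u\partial_xv+w(u)\partial_zv$. Averaging \eqref{eq:PE} in $z$ shows that we may take
\begin{equation}\label{eq:p}
p=-\overline{v^2}.
\end{equation}

Given $x_0\in\TT$, $\ell\in(0,\frac12]$ and $U>0$, we shall use the change of variables
\begin{equation}\label{eq:scale}
x=x_0+\ell\hat x,\qquad t=(\ell/U)\hat t,\qquad v=U\hat v,\qquad Z=U\hat Z .
\end{equation}
It gives the same system with period $1/\ell$, drag $\gamma\ell/U$, horizontal viscosity $\nu/(U\ell)$ and vertical viscosity $\nu\ell/U$. The dissipated energy is divided by $U^2\ell$. For this reason, in Subsection \ref{ssec:sol} and Section \ref{sec:front} we allow any period, and we replace $\nu\Delta$ by $\nu\partial_{xx}+\nu'\partial_{zz}$ with $0<\nu'\le\nu\le1$. On time intervals without forcing, the vorticity $\omega=\partial_zv$ satisfies
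\begin{equation}\label{eq:vort}
\partial_t\omega+v\partial_x\omega+w\partial_z\omega+\gamma\omega=\nu\partial_{xx}\omega+\nu'\partial_{zz}\omega,\qquad\omega|_{z=0,1}=0 .
\end{equation}

\subsection{Notions of solution}\label{ssec:sol}

An \emph{admissible path} is a function $Z=(z-\frac12)\zeta+G$, given together with this decomposition. Here $\zeta$ is c\`adl\`ag in $C^2(\TT)$, $G$ is c\`adl\`ag and of locally finite variation in $E$, and both vanish at time $0$. We set
\begin{gather*}
\sigma_t=\sup_{s\le t}\|\zeta(s)\|_{C^2},\qquad[Z]_t=\sigma_t+\operatorname{Var}_{[0,t]}(G;E),\\
\mathsf V_t^\pm=\sup\sum_k\big|\big(\partial_zG(t_k)-\partial_zG(t_{k-1})\big)^\pm\big|_\infty,\qquad\mathsf V_t=\max(\mathsf V_t^+,\mathsf V_t^-),
\end{gather*}
where the last supremum is over partitions of $[0,t]$. The \emph{step approximation} of $Z$ along a partition equals $Z(t_k)$ on $[t_k,t_{k+1})$.

\begin{definition}
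A solution with datum $v_0\in\Y$ is a function $v\in L^\infty_{\rm loc}([0,\infty);\Y)\cap L^2_{\rm loc}([0,\infty);V)$ such that $v-Z$ is continuous in $H$ and, for all $\psi\in V$ and $t\ge0$,
\[
\langle v(t)-v_0-Z(t),\psi\rangle+\int_0^t\big(\langle B(v,v)+\gamma v,\psi\rangle+\nu\langle v_x,\psi_x\rangle+\nu'\langle v_z,\psi_z\rangle\big)\dd s=0 .
\]
\end{definition}

\begin{lemma}\label{lem:wp}
For every $v_0\in\Y$ and every admissible path there is a unique solution. On balls of $\Y$, the map $v_0\mapsto v(t)$ is continuous for the norm of $H$. If $Z^n$ are step approximations with mesh tending to zero, the corresponding solutions satisfy $v^n-Z^n\to v-Z$ in $C([0,T];H)$ and $v^n\to v$ in $L^2(0,T;V)$. Each $v^n$ is smooth between the partition times. Moreover,
\begin{equation}\label{eq:sup}
\|v(t)\|_\Y\le e^{(\sigma_t-\gamma)t}\|v_0\|_\Y+e^{\sigma_tt}\big(\mathsf V_t+2\sigma_t+(1+\gamma)\sigma_tt\big).
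\end{equation}
If $t,\gamma,\sigma_t\le1$ and $\|v_0\|_\Y+\mathsf V_t\le4$, then, with an absolute constant $C$,
\begin{equation}\label{eq:onesided}
\pm\omega(t)\le\|v_0\|_\Y+\mathsf V_t^\pm+C\sigma_t .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Stability.} Let $v,u$ be solutions with paths $Z,Z'$. Put $\xi=Z-Z'$ and $y=v-u-\xi$. Then
\begin{gather*}
B(v,v)-B(u,u)=B(v,y)+B(y,u)+B(v,\xi)+B(\xi,u),\\
\langle B(v,y),y\rangle=0,\qquad\langle B(y,u),y\rangle=\langle w(y)u_z-2uy_x,y\rangle .
\end{gather*}
Hence, with $C$ depending on the viscosities, the drag and the period,
\begin{equation}\label{eq:stab}
\frac{\mathrm d}{\mathrm dt}|y|_2^2+\nu'|\nabla y|_2^2\le C(1+\|u\|_\Y^2)|y|_2^2+C\|\xi\|_E^2+C\|\xi\|_E(\|v\|_V+\|u\|_V)|y|_2 .
\end{equation}
This proves uniqueness and continuity in the datum. Taking $u=Z'=0$, it also bounds $v$ in $L^2(0,T;V)$ in terms of $|v_0|_2$ and $\sup_{t\le T}\|Z(t)\|_E$.

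\emph{The unforced equation.} Extend $v$ evenly in $z$. For trigonometric polynomial data the solution is global and smooth \cite{PTW}; the drag does not affect that result. By \eqref{eq:vort}, $|\omega|_2$ and $|\omega|_\infty$ do not increase. Fej\'er means do not increase these norms either, so \eqref{eq:stab} gives a solution for every $v_0\in\Y$.

Since $|B(v,v)|_q+|p_x|_q\le C\|v\|_\Y|v_x|_q$, the parabolic $L^q$ and Schauder estimates show that this solution is smooth for $t>0$. As $t\downarrow0$, we have $\omega(t)\rightharpoonup\omega(0)$ and $|\omega(t)|_2\le|\omega(0)|_2$. Thus $\omega(t)\to\omega(0)$ in $L^2$.

\emph{Step paths.} We concatenate unforced solutions. The function $\omega-\zeta$ jumps by the increments of $\partial_zG$. Between jumps it solves the equation in \eqref{eq:vort} with the source $-v\zeta_x+\nu\zeta_{xx}-\gamma\zeta$ and the boundary value $-\zeta$. For $s\le t$, the weak maximum principle gives
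\[
\pm\omega(s)\le e^{-\gamma s}\|v_0\|_\Y+\mathsf V_t^\pm+2\sigma_t+\sigma_t\int_0^se^{-\gamma(s-r)}\big(\|v(r)\|_\Y+1+\gamma\big)\dd r .
\]
Gr\"onwall's inequality for $e^{\gamma s}\|v(s)\|_\Y$ yields \eqref{eq:sup}. Inserting that bound in the integral yields \eqref{eq:onesided}.

\emph{General paths.} Step approximation does not increase $\sigma_t$ or $\mathsf V_t^\pm$. The paths $Z^n$ are bounded in $E$ and converge to $Z$ in $L^2(0,T;E)$. By \eqref{eq:stab}, $v^n-Z^n$ is a Cauchy sequence in $C([0,T];H)\cap L^2(0,T;V)$, and its limit gives a solution. The bounds at time $t$ pass to the limit along partitions containing $t$.
\end{proof}

When $Z$ is a L\'evy process, this pathwise construction gives an adapted Markov process on $\Y$, regarded as a Borel subset of $H$. A solution is \emph{stationary} if its datum is independent of $Z$ and has an invariant law on $\Y$.

\subsection{Assumptions on the noise}

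\begin{assumption}\label{asm:noise}
We have $Z=(z-\frac12)\zeta+G$, where $\zeta$ and $G$ are independent and either may vanish.
\begin{enumerate}
\item $\zeta$ is a centred square-integrable L\'evy process in $H^3(\TT)$, with Gaussian covariance $Q$ and L\'evy measure $\mathsf n_1$.
\item $G(t)=\int_0^t\int_Eg\,\tilde\eta(\mathrm ds,\mathrm dg)$, where $\tilde\eta$ is a compensated Poisson random measure with intensity $\mathrm dt\otimes\mathsf n_2$ and $\int_E(\|g\|_E+\|g\|_E^2)\,\mathsf n_2(\mathrm dg)<\infty$.
\end{enumerate}
\end{assumption}

Let $\delta>0$ be the small absolute constant fixed in Lemma \ref{lem:push}. For $x_0\in\TT$ and $\ell\in(0,\frac12]$, the set $\Fr(x_0,\ell)$ of \emph{front profiles} consists of the $g\in E$ such that
\[
-\delta<\partial_zg<1+\delta\ \text{ on }\overline{\mathcal O},\qquad
\int_{-\ell}^\ell\big|\overline{\partial_zg}(x_0+x)-\one_{\{x<0\}}\big|\dd x<\delta\ell .
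\]
This set is convex and open in $E$.

\begin{assumption}\label{asm:front}
For some $\Fr=\Fr(x_0,\ell)$, one of the following holds.
\begin{enumerate}
\item $(z-\frac12)\phi\in\Fr$ for some $\phi$ in the convex cone generated by $\operatorname{Ran}Q^{1/2}\cup\operatorname{supp}\mathsf n_1$.
\item $\mathsf n_2(a\Fr)>0$ for some $a>0$.
\end{enumerate}
\end{assumption}

\begin{example}\label{ex:noise}
Let $\phi$ be a Fej\'er mean of $\one_{(-1/2,0)}$ of sufficiently large degree $n_0$. Then $(z-\frac12)\phi\in\Fr(0,\frac12)$. Replace $z-\frac12$ by a smooth function of mean zero whose derivative is a cutoff, supported in $(0,1)$ and close to $1$ in $L^1$. Truncating its cosine series shows that $\Fr(0,\frac12)$ also contains a finite combination of the Stokes modes $e^{2\pi inx}\cos(\pi jz)$. The following noises are therefore covered.
\begin{enumerate}
\item $Z=(z-\frac12)\phi(x)L(t)$, where $L$ is any nonzero centred square-integrable real L\'evy process. If $L$ has only negative jumps, use the symmetry $z\mapsto1-z$.
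\item $\zeta$ is a Wiener process that forces all the Fourier modes $|n|\le n_0$ independently, and $G$ is arbitrary.
\item $\zeta=0$, and $\mathsf n_2$ has full support in the span of sufficiently many Stokes modes. Examples are Poisson kicks with Gaussian marks and isotropic tempered stable noise of index less than one.
\end{enumerate}
The assumptions are preserved by the small-noise scaling of \cite{SLS}, in which the jumps are multiplied by $\varepsilon$ and their intensity by $\varepsilon^{-1}$.
\end{example}

\section{Dissipation at a vorticity front}\label{sec:front}

In this section we work in the variables \eqref{eq:scale} and omit the hats. The period is at least $2$ and the front is at $x=0$. We write
\[
D(t)=\nu\int_0^t\int_{-1}^1\overline{v_x^2}\dd x\dd s,\qquad M=\max_zv,\qquad m=\min_zv,\qquad h=M-m .
\]

\begin{proposition}\label{prop:front}
There are absolute constants $\beta,\kappa\in(0,1)$ with the following property. Suppose that $\gamma,\nu\le\kappa$ and that the deterministic datum satisfies
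\begin{equation}\label{eq:good}
\|v_0\|_\Y\le1+\beta,\qquad\int_{-1}^1\big|h(0,x)-\one_{\{x<0\}}\big|\dd x\le\beta .
\end{equation}
Let $Z$ be a random admissible path such that $G$ is adapted, $\zeta$ is a martingale and $[Z]_1\le\kappa$ almost surely. Then $\|v(t)\|_\Y\le2$ for $t\le1$, and $\EE D(1)\ge\kappa$.
\end{proposition}

The case $Z=0$ is included. The proof occupies the next three subsections.

\subsection{A family of balance laws}

\begin{lemma}\label{lem:K}
Let $u:[0,1]\to\mathbb R$ be $2$-Lipschitz and let $\lambda\ge1$. There is a unique $K_\lambda(u)>\max u$ with $\overline{(K_\lambda(u)-u)^{-1}}=\lambda$, and
\begin{equation}\label{eq:gap}
e^{-2\lambda}\le K_\lambda(u)-\max u\le\lambda^{-1}\le K_\lambda(u)-\min u .
\end{equation}
\end{lemma}

\begin{proof}
For $r>0$ put $F(r)=\overline{(r+\max u-u)^{-1}}$. This function is continuous and strictly decreasing. If the maximum is attained at $z_0$, then $\max u-u\le2|z-z_0|$. Hence
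\[
F(r)\ge\int_0^1\frac{\mathrm dz}{r+2z}=\frac12\log\Big(1+\frac2r\Big),\qquad\frac1{r+\max u-\min u}\le F(r)\le\frac1r .
\]
These inequalities give all the assertions.
\end{proof}

Set $K_{-\lambda}(u)=-K_\lambda(-u)<\min u$. For $K=K_{\pm\lambda}(u)$, put $y=K-u$ and define the weighted average
\[
\mathcal A[f]=\overline{y^{-2}f}\big/\,\overline{y^{-2}} .
\]
By \eqref{eq:gap} and $\overline{y^{-2}}\ge\lambda^2$, both $|y|^{-1}$ and the weight in $\mathcal A$ are bounded by a constant $C_\lambda$. Suppose that $u$ depends smoothly on a parameter. By the implicit function theorem so does $K$, and differentiating $\overline{y^{-1}}=\pm\lambda$ twice gives
\begin{equation}\label{eq:deriv}
K'=\mathcal A[u'],\qquad K''=\mathcal A[u'']+2\mathcal A\big[y^{-1}(u'-K')^2\big].
\end{equation}

\begin{lemma}\label{lem:law}
Let $v$ be a smooth unforced solution with $\|v\|_\Y\le2$. Then $K=K_{\pm\lambda}(v(t,x,\cdot))$ satisfies
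\begin{equation}\label{eq:law}
\partial_tK+\partial_x\big(\tfrac12K^2+p-\nu K_x\big)=-2\mathcal A\big[y^{-1}\big(\nu(v_x-K_x)^2+\nu'v_z^2\big)\big]-\gamma\mathcal A[v].
\end{equation}
\end{lemma}

\begin{proof}
We apply $\mathcal A$ to the momentum equation. By \eqref{eq:deriv}, $\mathcal A[v_t]=K_t$, and $\mathcal A[p_x]=p_x$ because $p$ does not depend on $z$. Since $y^{-2}v_z=\partial_z(y^{-1})$ and $w$ vanishes at the walls,
\[
\overline{y^{-2}wv_z}=\overline{y^{-1}v_x}=\overline{y^{-2}(K-v)v_x}.
\]
Therefore $\mathcal A[vv_x+wv_z]=K\mathcal A[v_x]=KK_x$. For the viscous terms, \eqref{eq:deriv} and the Neumann condition give
\[
\mathcal A[v_{xx}]=K_{xx}-2\mathcal A\big[y^{-1}(v_x-K_x)^2\big],\qquad\mathcal A[v_{zz}]=-2\mathcal A[y^{-1}v_z^2].\qedhere
\]
\end{proof}

We say that a pair $(\rho,j)$ of bounded random functions of $(t,x)$ is \emph{conserved up to $r$} if
\[
\Big|\EE\Big(\int(\rho\varphi)(t)\dd x-\int(\rho\varphi)(0)\dd x-\int_0^t\!\!\int(\rho\varphi_t+j\varphi_x)\dd x\dd s\Big)\Big|\le r\|\varphi\|_{C^1}
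\]
for all $t\le1$ and all deterministic $\varphi\in C_c^1([0,1]\times(-1,1))$.

\begin{lemma}\label{lem:mean}
Let $Z$ be as in Proposition \ref{prop:front}, with any $\kappa\le1$, and let $v$ be driven by a step approximation of $Z$ along a deterministic partition. Suppose that $\|v\|_\Y\le2$ on $[0,1]$ and that $\gamma,\nu,\EE D(1)\le\kappa$. Then $(K,\frac12K^2+p)$ is conserved up to $C_\lambda\kappa^{1/2}$ for $K=K_{\pm\lambda}(v)$.
\end{lemma}

\begin{proof}
Integrate \eqref{eq:law} against $\varphi$ between the partition times. The endpoint values are attained, since $K$ is Lipschitz for the supremum norm by \eqref{eq:deriv}, and convergence in $H$ within a ball of $\Y$ implies convergence in $L^1_xL^\infty_z$. We have $K_x^2\le C_\lambda\overline{v_x^2}$. The right side of \eqref{eq:law} and the term $\nu K_x$ thus contribute at most
\[
C_\lambda\big(D(1)+\nu'+\gamma+(\nu D(1))^{1/2}\big)\|\varphi\|_{C^1}.
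\]

At time $t_k$ the solution jumps by $g_k=(z-\frac12)\zeta_k+G_k$, where $\zeta_k$ and $G_k$ are the increments over $(t_{k-1},t_k]$. Every column on the segment from $v(t_k-)$ to $v(t_k)$ is $2$-Lipschitz. By \eqref{eq:deriv}, the jump of $K$ equals $\mathcal A[g_k]$ with an error at most $C_\lambda(\zeta_k(x)^2+|G_k|_\infty^2)$.

Here $\mathcal A$ is evaluated at $v(t_k-)$, which is determined by the noise up to time $t_{k-1}$. Hence $\EE\mathcal A[(z-\frac12)\zeta_k]=0$. Finally, $\sum_k|G_k|_\infty\le\kappa$, and $\sum_k\EE\zeta_k(x)^2\le\kappa^2$ by the orthogonality of martingale increments.
\end{proof}

\subsection{A nonnegative conserved density}

Let $\varepsilon\in(0,\frac1{10})$ and $\lambda=\varepsilon^{-2}$. For a column $v$, define
\[
q^+=\lambda\big(K_\lambda(v)-M\big),\qquad q^-=\lambda\big(m-K_{-\lambda}(v)\big).
\]
These numbers measure how much of the column moves with nearly its largest or nearly its smallest velocity. By \eqref{eq:gap},
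\begin{equation}\label{eq:q}
\max(0,1-\lambda h)\le q^\pm\le1 .
\end{equation}
We consider the density and flux
\begin{align*}
N&=2-2h-q^+-q^-+9\varepsilon,\\
J&=-h(M+m)-q^+\Big(M+\frac{q^+}{2\lambda}\Big)-q^-\Big(m-\frac{q^-}{2\lambda}\Big).
\end{align*}
Up to the constant in $N$, the pair $(N,J)$ is a linear combination of the pairs $(X,\frac12X^2+p)$ with $X=M,m,K_\lambda,K_{-\lambda}$. The coefficients are $\lambda-2$, $2-\lambda$, $-\lambda$ and $\lambda$, so the pressure cancels.

\begin{lemma}\label{lem:column}
There is an absolute constant $C_0\ge1$ with the following property. Let $v$ be a column with $\overline v=0$ and $|v_z|\le1+\varepsilon$, and put $\iota=\one_{\{h>1/2\}}$. Then $N\ge\varepsilon$ and
\begin{equation}\label{eq:column}
\Big|M-\frac\iota2\Big|+\Big|m+\frac\iota2\Big|+\Big|\overline{v^2}-\frac\iota{12}\Big|+|J|\le C_0N .
\end{equation}
\end{lemma}

\begin{proof}
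Put $r=K_\lambda(v)-M\le\varepsilon^2$. The definition of $K_\lambda$ gives
\[
q^+=\int_0^1\frac r{r+M-v}\dd z\le|\{v>M-\varepsilon\}|+\varepsilon .
\]
In the same way, $q^-\le|\{v<m+\varepsilon\}|+\varepsilon$. Note also that $h\le1+\varepsilon$.

If $h>2\varepsilon$, these two sets are disjoint. By the Lipschitz bound, the complement of their union has measure at least $(h-2\varepsilon)/(1+\varepsilon)\ge h-3\varepsilon$. Hence
\begin{equation}\label{eq:qsum}
q^++q^-\le1-h+5\varepsilon,\qquad N\ge1-h+4\varepsilon\ge|1-h|+\varepsilon .
\end{equation}
If $h\le2\varepsilon$, then \eqref{eq:q} gives $N\ge5\varepsilon\geq h+\varepsilon$. In both cases $N\ge\min(h,|1-h|)+\varepsilon$.

Suppose that $h\le\frac12$. Then $|v|\le h\le N$, and \eqref{eq:column} follows from \eqref{eq:q}.

Suppose that $h>\frac12$. After reflecting $z$ if necessary, the minimum and the maximum are attained at points $z_1<z_2$. Then
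\[
\int_{z_1}^{z_2}(1+\varepsilon-v_z)\dd z\le1+\varepsilon-h\le N,\qquad1-(z_2-z_1)\le1-\frac h{1+\varepsilon}\le N .
\]
The integrand is nonnegative, so $\overline{|v_z-1|}\le CN$. Since $\overline v=0$, it follows that $|v-(z-\frac12)|\le CN$. This bounds the first three terms of \eqref{eq:column}. It also gives $|M+m|\le CN$, while \eqref{eq:qsum} gives $q^++q^-\le5N$. Hence $|J|\le CN$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{prop:front}]
We shall choose an absolute $\varepsilon$ at the end. Put $\beta=\varepsilon^3$, and let $\kappa$ be small in terms of $\varepsilon$. The constants $C$ and those implied by $O(\cdot)$ are absolute.

By \eqref{eq:onesided}, $\|v\|_\Y\le1+\beta+C\kappa\le1+\varepsilon$ on $[0,1]$, and the same holds for the step approximations. Their dissipations converge to $D(1)$ and have a deterministic bound, by \eqref{eq:stab}. It is therefore enough to treat a step approximation. Suppose that $\EE D(1)<\kappa$.

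\textbf{Step 1: the conservation laws.} Apply Lemma \ref{lem:mean} with the parameters $\pm\varepsilon^{-2}$ and $\pm\varepsilon^{-3}$. For small $\kappa$, the four resulting pairs are conserved up to $\varepsilon^3$. By \eqref{eq:gap}, $K_{\varepsilon^{-3}}$ and $K_{-\varepsilon^{-3}}$ are within $\varepsilon^3$ of $M$ and $m$. Hence $(M,\frac12M^2+p)$ and $(m,\frac12m^2+p)$ are conserved up to $C\varepsilon^3$. Taking linear combinations and using \eqref{eq:p}, we find that the pairs
\begin{equation}\label{eq:pairs}
(N,J),\qquad\big(h,\tfrac12h(M+m)\big),\qquad\big(M+m,\tfrac12(M^2+m^2)-2\overline{v^2}\big)
\end{equation}
are conserved up to $C\varepsilon$.

\textbf{Step 2: confinement.} By \eqref{eq:q}, $N\le2|1-h|+9\varepsilon$ and $N\le2\lambda h+9\varepsilon$. We use the first bound for $x<0$ and the second for $x>0$. Then \eqref{eq:good} gives
\[
\int_{-1}^1N(0,x)\dd x\le2\lambda\beta+18\varepsilon=20\varepsilon .
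\]
Let $\varphi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac34]$ and to $0$ on $[\frac78,\infty)$. Put $T_0=1/(4C_0)$ and $\varphi(t,x)=\varphi_0(|x|+C_0t)$ for $t\le T_0$. Since $|J|\le C_0N$, we have $N\varphi_t+J\varphi_x\le0$. The first pair in \eqref{eq:pairs} therefore gives
\begin{equation}\label{eq:conf}
\EE\int_{-1/2}^{1/2}N(t,x)\dd x\le C\varepsilon,\qquad t\le T_0 .
\end{equation}

\textbf{Step 3: the contradiction.} By Lemma \ref{lem:column}, the second and third pairs in \eqref{eq:pairs} equal
\[
(\iota,0)+O(N)\qquad\text{and}\qquad(0,\iota/12)+O(N).
\]
Fix $\psi\in C_c^\infty(-\frac12,\frac12)$ with $\psi(0)=1$. Test the second pair with $\psi'$. By \eqref{eq:conf} and \eqref{eq:good},
\[
\EE\int\iota(t,x)\psi'(x)\dd x=\int_{-1/2}^0\psi'\dd x+O(\varepsilon)=1+O(\varepsilon),\qquad t\le T_0 .
\]
Testing the third pair with $\psi$ now gives
\[
O(\varepsilon)=\frac1{12}\,\EE\int_0^{T_0}\!\!\int\iota\psi'\dd x\dd t=\frac{T_0}{12}+O(\varepsilon).
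\]
Since $T_0$ is absolute, this is impossible for small $\varepsilon$.
\end{proof}

\subsection{Formation of a front}

A \emph{push of mass $U$} on $[0,\tau]$ is a path
\[
Z^\sharp(t)=\int_{(0,t]}g_s\,\alpha(\mathrm ds),
\]
where $\alpha$ is a positive measure on $(0,\tau]$ of mass $U$, and $s\mapsto g_s$ is measurable with finitely many values in one set $\Fr(x_0,\ell)$. In the variables \eqref{eq:scale}, it becomes a push of mass $1$ with $x_0=0$ and $\ell=1$. We have no bound on $w$ that is uniform in $\nu$, so a short push cannot simply be treated as a jump. The next lemma deals with this.

\begin{lemma}\label{lem:push}
There is an absolute constant $\delta\in(0,\kappa/2)$ with the following property. Let $Z=Z^\sharp+Z^\flat$ on $[0,\tau]$, where $Z^\sharp$ is a push of mass $1$ with $x_0=0$ and $\ell=1$, and $Z^\flat$ is admissible. Suppose that
\[
\tau,\ \gamma,\ \|v_0\|_\Y,\ [Z^\flat]_\tau\le\delta,\qquad\nu\le\delta^3 .
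\]
Then either $D(\tau)\ge\delta^3$, or $v(\tau)$ satisfies \eqref{eq:good}.
\end{lemma}

\begin{proof}
Suppose that $D(\tau)<\delta^3$. The set defined by \eqref{eq:good} is closed in $H$. By Lemma \ref{lem:wp}, we may thus replace $Z$ by a step approximation along a partition containing $\tau$. Including $Z^\sharp$ in the part $G$, we have $\mathsf V_\tau^+\le1+2\delta$ and $\mathsf V_\tau^-\le2\delta$. Hence \eqref{eq:onesided} gives
\begin{equation}\label{eq:sign}
-C\delta\le\omega\le1+C\delta .
\end{equation}
Since $\overline\omega\le h\le\overline{|\omega|}$, it follows that $h=\overline\omega+O(\delta)$.

Put $\theta=\nu/\delta\le\delta^2$, $\chi(z)=\min\{1,z/\theta,(1-z)/\theta\}$ and $\Gamma=\overline{\chi\omega}$. Then $\Gamma=h+O(\delta)$. Between jumps, \eqref{eq:vort} gives
\[
\Gamma_t+\partial_x\overline{\chi v\omega}-\nu\Gamma_{xx}+\gamma\Gamma=\overline{\chi'w\omega}-\frac{\nu'}\theta\big(\omega|_{z=\theta}+\omega|_{z=1-\theta}\big).
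\]
The last term is $O(\delta)$. On the support of $\chi'$ we have $|w|\le(\theta\,\overline{v_x^2})^{1/2}$, and so
\[
\int_0^\tau\!\!\int_{-1}^1|\overline{\chi'w\omega}|\dd x\dd t\le C\big(\theta D(\tau)/\nu\big)^{1/2}\le C\delta .
\]
The jumps of $\Gamma$ add up to $\overline{\chi\partial_zZ(\tau)}=\overline{\partial_zZ^\sharp(\tau)}+O(\delta)$, and $Z^\sharp(\tau)$ is a front profile by convexity. As $\tau\le\delta$ and $|\Gamma(0)|\le\delta$, we obtain
\[
\Big|\int\big(h(\tau,x)-\one_{\{x<0\}}\big)\varphi(x)\dd x\Big|\le C\delta\|\varphi\|_{C^2},\qquad\varphi\in C_c^2(-1,1).
\]
Choose $\varphi$ within $\beta/4$ of $\operatorname{sign}x$ in $L^1(-1,1)$. Since $0\le h\le1+C\delta\le2$,
\[
\int_{-1}^1|h(\tau)-\one_{\{x<0\}}|\dd x\le\int_{-1}^1\big(h(\tau)-\one_{\{x<0\}}\big)\operatorname{sign}x\dd x+C\delta\le\frac\beta2+C_\beta\delta .
\]
Together with \eqref{eq:sign}, this gives \eqref{eq:good} for small $\delta$.
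\end{proof}

\section{Anomalous dissipation and the zeroth law}\label{sec:proofs}

We return to the original variables of \eqref{eq:PE}. Since $\ell\le1$, the change of variables \eqref{eq:scale} turns a bound $[Z]\le r$ into $[\hat Z]\le r/U$.

\subsection{Dissipation in finite time}

\begin{lemma}\label{lem:support}
Under Assumptions \ref{asm:noise} and \ref{asm:front}, there are arbitrarily large $U$ with the following property. For each $\tau\in(0,1]$, with positive probability, $Z=Z^\sharp+Z^\flat$ on $[0,\tau]$, where $Z^\sharp$ is a push of mass $U$ with profiles in $\Fr$ and $[Z^\flat]_\tau\le\delta U$.
\end{lemma}

\begin{proof}
Suppose that Assumption \ref{asm:front}(2) holds. The set $a\Fr$ is bounded away from zero, so $0<\mathsf n_2(a\Fr)<\infty$. Let $Z^\sharp$ be the sum of the jumps of $G$ in this set. Then $Z^\flat=Z-Z^\sharp$ is independent of $Z^\sharp$. Take $U=na$, with $n$ so large that $\PP([Z^\flat]_1\le\delta U)>0$. With positive probability there are exactly $n$ such jumps in $(0,\tau]$, and they form a push of mass $U$.

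Suppose that Assumption \ref{asm:front}(1) holds. Write $\phi=q+\sum_{i=1}^nc_ik_i$, with $q\in\operatorname{Ran}Q^{1/2}$, $c_i>0$ and distinct nonzero $k_i\in\operatorname{supp}\mathsf n_1$. Choose disjoint balls $B_i$ around the $k_i$, bounded away from zero, whose radius $r$ measured in $C^2$ satisfies $r\sum c_i\le\delta/4$. By the L\'evy--It\^o decomposition, the following events are independent:
\begin{enumerate}
\item the Gaussian part of $\zeta$ stays within distance $1$ of $(t/\tau)Uq$ in $C^2$ for $t\le\tau$;
\item for all $i$ and $t\le\tau$, the number of jumps of $\zeta$ in $B_i$ up to time $t$ differs from $(t/\tau)Uc_i$ by at most $2$;
\item the remaining part $Z'$ of $Z$ satisfies $[Z']_1\le\delta U/2$.
\end{enumerate}
The first has positive probability by the support theorem for Gaussian measures. The second concerns finitely many independent Poisson processes with positive rates, and also has positive probability. So does the third when $U$ is large. On their intersection, take $Z^\sharp=(t/\tau)U(z-\frac12)\phi$. Then $[Z^\flat]_\tau\le\frac34\delta U+C$, with $C$ independent of $U$ and $\tau$.
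\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
\textbf{Step 1: starting from a front.} Suppose that $v_0$ satisfies \eqref{eq:good} in the variables \eqref{eq:scale}, and that $\nu\le\delta^3U\ell$. We claim that, if $U$ is large in terms of $\gamma$, $\ell$ and the law of $Z$, then
\begin{equation}\label{eq:step1}
\nu\,\EE\int_0^{\ell/U}|v_x|_2^2\dd t\ge\tfrac12\kappa U^2\ell .
\end{equation}

In this step we move the compensated jumps of $\zeta$ of $H^3$ norm greater than $1$ into $G$. Then $\zeta$ is a martingale with jumps bounded by $1$. Let
\[
S=\inf\{t:\|\zeta(t)\|_{H^3}+\operatorname{Var}_{[0,t]}(G;E)>1\},
\]
which is almost surely positive. Define $\tilde Z$ by stopping $\zeta$ at $S$ and by keeping $G$ equal to $G(S-)$ from time $S$ on. Then $[\tilde Z]_t\le C$ for all $t$.

For large $U$, Proposition \ref{prop:front} applies to the solution $\tilde v$ driven by $\tilde Z$. Its mean dissipation up to time $\ell/U$ is at least $\kappa U^2\ell$, and $|\tilde v|\le U$ on that interval. Before $S$ we have $\tilde v=v$. After $S$ the solution $\tilde v$ is unforced, so it dissipates at most $U^2$. The left side of \eqref{eq:step1} is thus at least $\kappa U^2\ell-U^2\PP(S\le\ell/U)$. This proves the claim.

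\textbf{Step 2: starting from a bounded state.} Fix $U$ as in Lemma \ref{lem:support}, so large that Step 1 applies and
\[
R\le\delta U,\qquad\gamma\ell\le\delta U,\qquad2\ell/U\le\min(T,1).
\]
Put $\tau=\delta\ell/U$ and $\nu_0=\min(1,\delta^3U\ell)$. The event in Lemma \ref{lem:support} depends on the noise up to time $\tau$. Its probability $p_0>0$ is independent of $\nu$ and $v_0$.

On this event, Lemma \ref{lem:push} leaves two possibilities. Either $\nu\int_0^\tau|v_x|_2^2\dd t\ge\delta^3U^2\ell$, or $v(\tau)$ is a datum as in Step 1. In the second case we apply \eqref{eq:step1} after time $\tau$, by the Markov property. Since $\delta^3\le\kappa/2$, the theorem holds with $c=p_0\delta^3U^2\ell$.
\end{proof}

\subsection{Stationary solutions}

\begin{proof}[Proof of Theorem \ref{thm:zeroth}]
\textbf{Step 1: recurrence, uniformly in $\nu$.} By Doob's inequality, $\EE\sigma_T\le CT^{1/2}$. Fix $T\le1$ with $\EE\sigma_T<\gamma$. Applying \eqref{eq:sup} on successive intervals gives
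\[
\|v((n+1)T)\|_\Y\le a_n\|v(nT)\|_\Y+b_n .
\]
The pairs $(a_n,b_n)$ are independent, identically distributed and independent of $\nu$. They satisfy $\EE\log a_0<0$ and $\EE\log^+b_0<\infty$. Iteration yields
\[
\|v(nT)\|_\Y\le a_0\cdots a_{n-1}\|v_0\|_\Y+R_n,
\]
where $R_n$ has the law of $\sum_{k<n}a_0\cdots a_{k-1}b_k$. By the strong law of large numbers, the product tends to zero and the series converges almost surely. Hence there is $R$, independent of $\nu$, such that
\begin{equation}\label{eq:rec}
\liminf_{n\to\infty}\PP\big(\|v(nT)\|_\Y\le R\big)\ge\tfrac12
\end{equation}
for every deterministic or random datum in $\Y$. One more application of \eqref{eq:sup} shows that the family $\{\|v(t)\|_\Y\}_{t\ge0}$ is tight.

\textbf{Step 2: existence and the energy balance.} The drift is locally square integrable in $V'$, and $\langle B(v,v),v\rangle=0$. The It\^o formula for the square of the norm \cite{GK} gives, for a deterministic datum,
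\begin{equation}\label{eq:energy}
\EE|v(t)|_2^2+2\EE\int_0^t\big(\nu|\nabla v|_2^2+\gamma|v|_2^2\big)\dd s=|v_0|_2^2+2It .
\end{equation}
The sets $\{\|v\|_\Y+\|v\|_V\le r\}$ are compact in $H$. By Step 1 and \eqref{eq:energy}, the time averages of the laws of $v(t)$ give their complements uniformly small mass for large $r$. The transition operators map $C_b(H)$ to bounded functions that are continuous on each of these sets, by Lemma \ref{lem:wp}. The Krylov--Bogoliubov argument therefore gives an invariant measure on $\Y$.

By \eqref{eq:energy}, $\EE|v(t)|_2^2\le e^{-2\gamma t}|v_0|_2^2+I/\gamma$. Truncating $|v|_2^2$ and letting $t\to\infty$ shows that every invariant measure has a finite second moment in $H$. Thus every stationary solution satisfies
\begin{equation}\label{eq:balance}
\nu\,\EE|\nabla v|_2^2+\gamma\,\EE|v|_2^2=I .
\end{equation}

\textbf{Step 3: the dissipation.} Let $c_1,\nu_0$ be given by Theorem \ref{thm:finite} for the above $R$ and $T$. By the Markov property,
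\[
\nu\,\EE\int_{nT}^{(n+1)T}|v_x|_2^2\dd t\ge c_1\PP\big(\|v(nT)\|_\Y\le R\big).
\]
With \eqref{eq:rec} and \eqref{eq:balance}, this proves (1) and (3) with the constant $c_2=c_1/(2T)$.

\textbf{Step 4: the flux.} Put $I_k=\frac12\EE|P_kZ(1)|_2^2$, so that $I_k\uparrow I$. For a stationary solution, the It\^o formula for $|P_kv|_2^2$ gives
\[
\Pi_k=I_k-\nu\,\EE|\nabla P_kv|_2^2-\gamma\,\EE|P_kv|_2^2\le I .
\]
Combining this identity with \eqref{eq:balance}, we obtain
\[
\Pi_k\ge\nu\,\EE|v_x|_2^2-\nu\,\EE|\partial_xP_kv|_2^2-(I-I_k)\ge c_2-4\pi^2k^2\nu I/\gamma-(I-I_k).
\]
The right side is at least $c_2/2$ when $k$ is large and $k^2\nu$ is small. This proves (2), after decreasing $c$.
\end{proof}

\subsection{A smooth periodic force}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Let $\ell=\frac12$, and let $g\in\Fr(0,\ell)$ be the combination of Stokes modes found in Example \ref{ex:noise}. Choose $U\ge\gamma\ell/\delta$ and put $\tau=\delta\ell/U$. Choose $T\ge\tau+\ell/U$ with $e^{-\gamma(T-\tau)}\le\delta/8$. Let $\alpha\ge0$ be smooth and $T$-periodic, supported in $(0,\tau)$ modulo $T$, with $\int_0^\tau\alpha\dd t=U$. We take $f=\alpha(t)g$.

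Apply \eqref{eq:sup}, with $\zeta=0$, to the forced and the unforced part of each period. This gives
\[
\sup_{nT\le t\le(n+1)T}\|v(t)\|_\Y\le\|v(nT)\|_\Y+2U,\qquad
\|v((n+1)T)\|_\Y\le\frac\delta8\big(\|v(nT)\|_\Y+2U\big).
\]
Hence $\|v(nT)\|_\Y\le\delta U$ for all large $n$, and $\|v(t)\|_\Y\le3U$ for all large $t$. Let $\nu\le\delta^3U\ell$. By Lemma \ref{lem:push}, followed if necessary by Proposition \ref{prop:front} with zero forcing,
\[
\nu\int_{nT}^{(n+1)T}|v_x|_2^2\dd t\ge\delta^3U^2\ell
\]
for all large $n$. The theorem follows with $c=\delta^3U^2\ell/T$.
\end{proof}

\subsection{Rare kicks without drag}

\begin{proof}[Proof of Theorem \ref{thm:kicks}]
All constants below are independent of $\nu$.

\textbf{Step 1: invariant measures.} Between the kicks, \eqref{eq:vort} is a diffusion equation with a divergence-free drift and Dirichlet conditions. For an unforced solution, the Poincar\'e inequality and Nash's estimate \cite{Nash}, whose constant does not depend on such a drift, give
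\begin{equation}\label{eq:nash}
|\omega(t)|_2\le e^{-\pi^2\nu t}|\omega(0)|_2,\qquad|\omega(t)|_\infty\le C(\nu t)^{-1/2}|\omega(0)|_2 .
\end{equation}
The kicks are centred and arrive at a rate proportional to $\nu$. For the forced solution we therefore have
\begin{gather*}
\EE|\omega(t)|_2^2\le e^{-2\pi^2\nu t}|\omega(0)|_2^2+C,\\
\|v(t+\nu^{-1})\|_\Y\le C|\omega(t)|_2+\operatorname{Var}_{[t,t+1/\nu]}(Z;E).
\end{gather*}
The second inequality uses the linearity of \eqref{eq:vort} for a given drift, together with the maximum principle.

As in Step 2 of the proof of Theorem \ref{thm:zeroth}, invariant measures on $\Y$ exist, and each satisfies $\int|\omega|_2^2\dd\mu_\nu\le C$. Since $|v|_2\le|\omega|_2$ and $I=\nu I_0$, identity \eqref{eq:energy} gives $\int|\nabla v|_2^2\dd\mu_\nu=I_0$. In particular, the family $\{\mu_\nu\}$ is tight in $H$.

\textbf{Step 2: the defect.} Consider a stationary solution. With probability at least $\frac12$ we have $|\omega(0)|_2\le C$. Independently of this, the interval $[0,s/\nu]$ contains no kick with probability $e^{-s\mathsf n(E)}$. Taking $s$ large in \eqref{eq:nash} and using stationarity, we find $p_0>0$ such that
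\[
\mu_\nu\big(\|v\|_\Y\le\delta a\big)\ge p_0 .
\]

Put $T=2\ell/a$, and let $A$ be the event that $[0,T]$ contains a kick. Then $\PP(A)\le C\nu$. With probability at least $c\nu$, we have $\|v(0)\|_\Y\le\delta a$ and there is exactly one kick in $[0,T]$, which occurs before time $\delta\ell/a$ and belongs to $a\Fr(x_0,\ell)$. On this event, Lemma \ref{lem:push} and Proposition \ref{prop:front} with $U=a$ give $\nu\int_0^T|v_x|_2^2\dd t\ge\delta^3a^2\ell$ for small $\nu$. Hence
\[
\EE\Big[\one_A\int_0^T|\nabla v|_2^2\dd t\Big]\ge cT
\]
for some $c>0$. For every $n$, it follows that
\[
\int\min(|\nabla v|_2^2,n)\dd\mu_\nu\le\frac1T\,\EE\Big[\one_{A^c}\int_0^T|\nabla v|_2^2\dd t\Big]+n\PP(A)\le I_0-c+Cn\nu .
\]
The integrand on the left is bounded and lower semicontinuous on $H$. We let $\nu\to0$ along the convergent sequence, and then $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}
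\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber, \emph{A sufficient condition for the Kolmogorov 4/5 law for stationary martingale solutions to the 3D Navier--Stokes equations}, Comm. Math. Phys. 367 (2019).
\bibitem{BL} T. B. Benjamin and M. J. Lighthill, \emph{On cnoidal waves and bores}, Proc. Roy. Soc. London A 224 (1954).
\bibitem{Benney} D. J. Benney, \emph{Some properties of long nonlinear waves}, Stud. Appl. Math. 52 (1973).
\bibitem{BF} H. Bessaih and B. Ferrario, \emph{Inviscid limit of stochastic damped 2D Navier--Stokes equations}, Nonlinearity 27 (2014).
\bibitem{BK} A. Boritchev and S. Kuksin, \emph{One-Dimensional Turbulence and the Stochastic Burgers Equation}, Amer. Math. Soc., 2021.
\bibitem{BMT} D. W. Boutros, S. Markfelder and E. S. Titi, \emph{On energy conservation for the hydrostatic Euler equations: an Onsager conjecture}, Calc. Var. Partial Differential Equations 62 (2023).
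\bibitem{BD} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. 400 (2023).
\bibitem{CINT} C. Cao, S. Ibrahim, K. Nakanishi and E. S. Titi, \emph{Finite-time blowup for the inviscid primitive equations of oceanic and atmospheric dynamics}, Comm. Math. Phys. 337 (2015).
\bibitem{CT} C. Cao and E. S. Titi, \emph{Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics}, Ann. of Math. 166 (2007).
\bibitem{Ches} A. Cheskidov, \emph{Dissipation anomaly and anomalous dissipation in incompressible fluid flows}, arXiv:2311.04182.
\bibitem{CR} P. Constantin and F. Ramos, \emph{Inviscid limit for damped and driven incompressible Navier--Stokes equations in $\mathbb R^2$}, Comm. Math. Phys. 275 (2007).
\bibitem{FGV} S. Friedlander, N. Glatt-Holtz and V. Vicol, \emph{Inviscid limits for a stochastically forced shell model of turbulent flow}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).
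\bibitem{Frisch} U. Frisch, \emph{Turbulence: The Legacy of A. N. Kolmogorov}, Cambridge Univ. Press, 1995.
\bibitem{GKVZ} N. Glatt-Holtz, I. Kukavica, V. Vicol and M. Ziane, \emph{Existence and regularity of invariant measures for the three dimensional stochastic primitive equations}, J. Math. Phys. 55 (2014).
\bibitem{GK} I. Gy\"ongy and N. V. Krylov, \emph{On stochastic equations with respect to semimartingales II. It\^o formula in Banach spaces}, Stochastics 6 (1982).
\bibitem{Kato} T. Kato, \emph{Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary}, in Seminar on Nonlinear Partial Differential Equations, Springer, 1984.
\bibitem{KS} S. Kuksin and A. Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge Univ. Press, 2012.
\bibitem{LLTW} J. Li, L. Liu, E. S. Titi and D. Wang, \emph{Uniqueness of Leray--Hopf weak solutions to the two-dimensional viscous primitive equations}, arXiv:2610.11339.
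\bibitem{LLL} Q. Lin, R. Liu and K. Lu, \emph{Spectral gap for the stochastic primitive equations under degenerate Brownian forcing}, arXiv:2610.05814.
\bibitem{LTW} J.-L. Lions, R. Temam and S. Wang, \emph{On the equations of the large-scale ocean}, Nonlinearity 5 (1992).
\bibitem{Miura} R. M. Miura, \emph{Conservation laws for the fully nonlinear long wave equations}, Stud. Appl. Math. 53 (1974).
\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).
\bibitem{PTW} M. Petcu, R. Temam and D. Wirosoetisno, \emph{Existence and regularity results for the primitive equations in two space dimensions}, Commun. Pure Appl. Anal. 3 (2004).
\bibitem{Renardy} M. Renardy, \emph{Ill-posedness of the hydrostatic Euler and Navier--Stokes equations}, Arch. Ration. Mech. Anal. 194 (2009).
\bibitem{SLS} Z. Shen, X. Li and C. Sun, \emph{Well-posedness and large deviations for 3D primitive equations with jumps}, arXiv:2611.07274.
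\bibitem{SG} C. Sun and H. Gao, \emph{Well-posedness for the stochastic 2D primitive equations with L\'evy noise}, Sci. China Math. 56 (2013).
\bibitem{Zakharov} V. E. Zakharov, \emph{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. 14 (1980).
\end{thebibliography}
\end{document}
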